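# Asymptotic expansion at any order of advection–diffusion in a fast two-dimensional flow with saddle points

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study a scalar that diffuses with a small coefficient $\varepsilon$ while it is transported by a steady incompressible flow on a closed surface. The stream function is any Morse function with saddle points. As $\varepsilon\to0$, layers of thickness $\sqrt\varepsilon$ form along the separatrices and meet at the saddles. We prove that the resolvent, the simple eigenvalues and the effective diffusivity have expansions at any order in powers of $\sqrt\varepsilon$ and $\ln\varepsilon$, whose first term is the Freidlin–Wentzell limit. At each order, the matching across the saddles reduces to one fixed system of convolution equations, and its solvability reduces to finitely many scalar relations. For the cellular flow $\sin x_1\sin x_2$, the correction to the Childress–Soward law has exact order $\varepsilon^{3/2}\ln(1/\varepsilon)$, and we give its coefficient in closed form.

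**Keywords:** matched asymptotic expansions, Freidlin–Wentzell averaging, effective diffusivity, cellular flows, corner singularities.

## Introduction

Transport by a fast incompressible flow in the presence of weak diffusion occurs in dynamo theory [3, 18], oceanography [15], heat transfer [16, 17] and front propagation [2]; see [12] for a review. In two dimensions, the scalar is quickly averaged along the closed streamlines. Neighbouring cells then communicate only through thin layers around the separatrices.

The leading order is well understood. Childress [3] found that the effective diffusivity of the cellular flow behaves like $\nu_0\sqrt\varepsilon$, and Soward [18] computed $\nu_0$ by the Wiener–Hopf method; see also [16, 17]. Fannjiang and Papanicolaou [4] justified this law by variational principles, and Koralov [11] treated general periodic flows. Freidlin and Wentzell [5] proved that the slow motion converges to a diffusion on the graph of streamlines. Berestycki, Hamel and Nadirashvili [2] identified the limit of the principal eigenvalue. The works closest to ours are those of Novikov, Papanicolaou and Ryzhik [14] and of Sowers [19], who justify the leading term of the layers with error bounds.

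To our knowledge, no expansion at any order has been proven in the presence of saddles, and the second term of the effective diffusivity was not known even for the cellular flow. The obstacle lies at the corners of the cells. The usual layer coordinates degenerate there, and two layers carrying different values are joined into a discontinuous profile. Each new term is then more singular than the previous one. The corners already require separate estimates at leading order [10, 14], and the formal analysis of Haynes and Vanneste [9] shows, in a large deviation regime, that they generate logarithms.

We obtain the full expansion without any assumption of symmetry or on the connections between saddles. The proof rests on three points.

- At each saddle, the two outgoing layers are treated as a single layer that runs smoothly through the saddle. No inner elliptic problem is then needed.
- All singular behaviours are removed algebraically, by inverting model operators on series of powers and logarithms.
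- What remains is one convolution system, the same at all orders, with one solvability condition per connected component of the separatrix set.

We use the standard description of matched expansions by functions on a manifold with corners, due to Melrose [13]; see Grieser [6, 7]. Singular terms are generated by geometric series of operators that shift the degree, a device used by Baudet [1] for a corner with a thin layer.

Section 1 states the results and describes the zones of the expansion. Section 2 formulates the matching conditions. Section 3 builds the expansion, and Section 4 justifies it. Section 5 is devoted to the cellular flow.

## 1 The problem and the method

### 1.1 Definition of the problem and main results

Let $\Sigma$ be a smooth, closed, connected, oriented Riemannian surface. Let $\psi\in C^\infty(\Sigma,\mathbb R)$ be a Morse function with at least one saddle, and let $b:=\nabla^\perp\psi$. Given $c\in C^\infty(\Sigma,\mathbb R)$, we consider
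$$P_\varepsilon:=\varepsilon^{-1}b\cdot\nabla-\Delta+c .$$
Let $\mathcal I:=\{u\in H^1(\Sigma)\mid b\cdot\nabla u=0\}$ and
$$\mathfrak a_\lambda(u,w):=\int_\Sigma\nabla u\cdot\nabla\bar w+(c-\lambda)u\bar w .$$
The form $\mathfrak a_0$ on $\mathcal I$ defines a self-adjoint operator $P_0$ with compact resolvent in the $L^2$ closure of $\mathcal I$. It is the Freidlin–Wentzell operator.

We denote by $\Gamma_1,\Gamma_2,\dots$ the finitely many connected components of level sets of $\psi$ that contain a saddle, and by $\Gamma$ their union. Each $\Gamma_v$ is an oriented graph whose edges are the *separatrices*. The components of $\Sigma\setminus\Gamma$ are the *cells*. A cell is an annulus, or a disc around an extremum (its *centre*), and it is filled by closed streamlines parametrized by $\psi$.

We say that $q_\varepsilon$ has a *complete expansion* if there are integers $n_k$ and coefficients $q_{k,p}$ such that
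$$\forall K\in\mathbb N,\qquad q_\varepsilon=\sum_{k=0}^K\sum_{p=0}^{n_k}\varepsilon^{k/2}\ln^p\!\varepsilon\;q_{k,p}+o(\varepsilon^{K/2})\quad\text{as }\varepsilon\to0 .$$

**Theorem 1.1: expansion of the resolvent.** Let $f\in C^\infty(\Sigma)$ and $\lambda\in\mathbb C\setminus\operatorname{Sp}P_0$. For small $\varepsilon$, the function $u_\varepsilon:=(P_\varepsilon-\lambda)^{-1}f$ exists and belongs to the space $\mathcal A(X)$ of Definition 2.1. In particular:

1. $u_\varepsilon$ has a complete expansion in $C^\infty_{\rm loc}(\Sigma\setminus\Gamma)$;
2. it has complete expansions in the stretched variables $(\theta,h)$ and $(x,Y)$ of Section 1.2, along the separatrices and at the saddles;
3. $\int_\Sigma gu_\varepsilon$ has a complete expansion for every $g\in C^\infty(\Sigma)$.

If $c=0$ and $\int f=0$, the same holds for the solution of $P_\varepsilon u_\varepsilon=f$ with zero mean.

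When $\Sigma$ is a flat torus and $\xi$ is a unit vector, the *effective diffusivity* is
$$D_\varepsilon:=\frac{\varepsilon}{|\Sigma|}\int_\Sigma|\xi+\nabla\eta_\varepsilon|^2,\qquad\text{where}\quad b\cdot\nabla\eta_\varepsilon-\varepsilon\Delta\eta_\varepsilon=-b\cdot\xi,\quad\int_\Sigma\eta_\varepsilon=0 .$$

**Theorem 1.2: eigenvalues and effective diffusivity.**

1. Let $\lambda_0$ be a simple eigenvalue of $P_0$. For small $\varepsilon$, $P_\varepsilon$ has exactly one eigenvalue near $\lambda_0$, and this eigenvalue has a complete expansion.
2. On a flat torus, $\varepsilon D_\varepsilon$ has a complete expansion.

**Theorem 1.3: the cellular flow.** Let $\Sigma=(\mathbb R/2\pi\mathbb Z)^2$ and $\psi=\sin x_1\sin x_2$. The expansion of $D_\varepsilon$ contains only the terms $\varepsilon^{k+1/2}\ln^p\varepsilon$ with $0\le p\le k$, and
$$D_\varepsilon=\nu_0\,\varepsilon^{1/2}+\nu_1\,\varepsilon^{3/2}\ln\frac1\varepsilon+O(\varepsilon^{3/2}).$$
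With $\beta(s):=\sum_{n\ge0}(-1)^n(2n+1)^{-s}$, the constants are
$$\nu_0=\sqrt{\tfrac8\pi}\,\beta(\tfrac12)=1.0654\ldots,\qquad \nu_1=\frac{\nu_0^3}{24}+\frac{(\pi-1)\,\beta(\frac32)}{3\sqrt2\,\pi^{3/2}}=0.1287\ldots$$

The constant $\nu_0$ is Soward's. Since $\nu_1\ne0$, the logarithms cannot be removed from Theorems 1.1 and 1.2(2).

### 1.2 The zones of the expansion

**Notations:** We set $\delta:=\sqrt\varepsilon$ and
$$L:=\varepsilon(P_\varepsilon-\lambda)=b\cdot\nabla-\delta^2(\Delta-c+\lambda).$$
Near $\Gamma_v$, let $\Psi:=\psi-\psi_{|\Gamma_v}$ and $h:=\Psi/\delta$. We write $\langle h\rangle:=\sqrt{1+h^2}$. The interval $\overline{\mathbb R}:=[-\infty,+\infty]$ has the coordinate $1/h$ near its ends, and $\mathcal S$ is the Schwartz space on $\mathbb R$.

Fix a function $m$ that equals $|\Psi|$ near $\Gamma$ and is a smooth positive function of $\psi$ in each cell. We set
$$\rho:=\sqrt{m^2+\delta^2},\qquad\sigma:=\delta/\rho .$$
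Thus $\delta=\rho\sigma$, and $\sigma=1/\langle h\rangle$ near $\Gamma$. Both $\rho$ and $\sigma$ are constant along the flow. Finally, $\chi$ is a smooth function equal to $1$ near $0$ and to $0$ on $[\frac12,\infty)$.

On a separatrix $e$, let $\theta:=\int|\nabla\psi|\,\mathrm dl\in[0,\Theta_e]$, measured from the upstream saddle. Near a saddle, the Morse lemma gives coordinates in which
$$\Psi=xy,\qquad b\cdot\nabla=\omega\,(x\partial_x-y\partial_y),\qquad\omega>0\text{ smooth}.$$
On the outgoing axis $y=0$ we have $\theta=\frac12x^2a(x)^2$ with $a$ smooth and positive. Replacing $(x,y)$ by $(xa(x),y/a(x))$, we assume that $\theta=x^2/2$ there. We set $Y:=y/\delta$, so that $h=xY$.

We attach a boundary to $\Sigma\times(0,\delta_0)$ at $\delta=0$ by means of four kinds of charts:

- *cell zone:* $(z,\delta)$ with $z\notin\Gamma$;
- *layer zone:* $(\theta,h,\rho)$ with $h\in\overline{\mathbb R}$, near a regular point of $\Gamma$, where $\theta$ is extended smoothly;
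- *saddle zone:* $(x,Y,\delta)$ with $Y\in\mathbb R$;
- *corner zones:* $(r,\tau,h)$ with $h\in\overline{\mathbb R}$, on each of the sets $\pm Y>1$, where $r:=|y|$ and $\tau:=\sqrt{x^2+Y^{-2}}$.

In a corner zone,
$$\rho=r\tau,\qquad x=\pm\tau h/\langle h\rangle,\qquad 1/|Y|=\tau\sigma .$$

These charts define a manifold with corners $X$. It is obtained from $\Sigma\times[0,\delta_0)$ by taking polar coordinates around $\Gamma\times\{0\}$. At each saddle this is done first around the outgoing axis and then around the incoming one. In particular, $X$ does not depend on the Morse coordinates.

The set $\{\sigma=0\}$ consists of one face $\overline\Omega$ for each cell $\Omega$. The set $\{\rho=0\}$ contains one *corner line* $\{r=\tau=0\}\simeq\overline{\mathbb R}$ at the downstream end of each separatrix. We denote by $E$ the surface obtained by cutting $\{\rho=0\}$ along these lines. Each corner line appears twice in $\partial E$:

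- on the *incoming side* $\{\tau=0\}$, with coordinates $(r,h)$;
- on the *outgoing side* $\{r=0\}$, with coordinates $(\tau,h)$.

## 2 Matching conditions

### 2.1 The spaces $\mathcal A$

Let $M$ be a manifold with corners, with local boundary coordinates $t_1,\dots,t_l\ge0$. A differential operator is *tangential* if it is locally a polynomial, with smooth coefficients, in the $t_i\partial_{t_i}$ and the derivatives in the other coordinates.

**Definition 2.1: the spaces $\mathcal A$.** A function belongs to $\mathcal A(M)$ if, for every $n\in\mathbb N$, it is locally a polynomial in $\ln t_1,\dots,\ln t_l$ whose coefficients are $C^n$ up to the boundary. It is *flat* at $t_i=0$ if it belongs to $t_i^k\mathcal A$ for all $k$. For functions of $\delta$ we write $\mathcal A_0:=\mathcal A([0,\delta_0))$.

These are the polyhomogeneous functions with exponents in $\mathbb N$. Membership in $\mathcal A(X)$ expresses both the existence of an expansion in each zone and the agreement of these expansions on the overlaps. We use the following standard properties [13, 6].

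**Proposition 2.2.**

1. $\mathcal A(M)$ is an algebra, stable under tangential operators. If $l=1$, the inverse of a continuous nonvanishing element of $\mathcal A$ is in $\mathcal A$.
2. *Expansion.* Let $t$ be a boundary coordinate and $u\in\mathcal A$. There are unique $u_{k,p}\in\mathcal A(\{t=0\})$ such that $u-\sum_{k<K}\sum_{p\le n_k}t^k\ln^pt\;u_{k,p}\in t^K\mathcal A$ for all $K$.
3. *Borel summation.* Let $t=t_1\cdots t_l$ and $u_k\in t^k\mathcal A$. There is $u\in\mathcal A$ with $u-\sum_{k<K}u_k\in t^K\mathcal A$ for all $K$. Series $\sum_k\sum_{p\le n_k}t^k\ln^pt\;u_{k,p}$ in one variable $t$, with coefficients in a fixed Fréchet space, can also be summed in this way.
4. *Push-forward.* If $u\in\mathcal A$ has compact support in a chart $(t_1,\dots,t_l,w)$, then
$$t\mapsto\int_{t_1\cdots t_l=t}u\;\frac{\mathrm dt_2}{t_2}\cdots\frac{\mathrm dt_l}{t_l}\,\mathrm dw$$
belongs to $\mathcal A([0,1))$.

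Points 1–3 follow from Taylor's formula and Borel's lemma. Point 4 is a case of Melrose's push-forward theorem.

We apply point 2 at $\{\rho=0\}$ and express the logarithm of the boundary coordinate through $\ln\delta$. The leading part of $u\in\mathcal A(X)$ becomes a finite sum $\sum_p\ln^p\delta\;u_p$ with $u_p\in\mathcal A(E)$. We call the $u_p$ the *layer traces* of $u$. They all vanish if and only if $u\in\rho\mathcal A(X)$.

**Lemma 2.3: structure of $L$.**

1. The operators $b\cdot\nabla$ and $\sigma^{-2}(L-b\cdot\nabla)$ are tangential on $X$.
2. In a corner zone, $L=-\omega_0\mathcal D+r\mathcal B_1+\tau\mathcal B_2$, where $\mathcal D:=r\partial_r-\tau\partial_\tau$, $\omega_0:=\omega(0,0)$, and $\mathcal B_1,\mathcal B_2$ are tangential.
3. The layer traces of $Lu$ are the $Nu_p$, where
$$N=|\nabla\psi|^2(\partial_\theta-\partial_h^2)\ \text{ along a separatrix},\qquad N=\omega(x,0)\,(x\partial_x-Y\partial_Y-\partial_Y^2)\ \text{ at a saddle}.$$

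*Proof:* In a corner zone, derivatives at fixed $\delta$ are given by
$$\tau\partial_x=\pm\big(\langle h\rangle\partial_h+h\sigma\,\tau\partial_\tau\big),\qquad y\partial_y=r\partial_r+h\partial_h-\sigma^2\tau\partial_\tau .$$
Hence $x\partial_x-y\partial_y=-\mathcal D$. Moreover $\delta\partial_x=\sigma r\,(\tau\partial_x)$ and $\delta\partial_y=\pm\sigma\tau\,(y\partial_y)$. This gives point 2, and point 1 in this zone. In the other zones, point 1 follows directly from the chain rule.

For point 3, note that $L$ commutes with functions of $\delta$. We let $\delta\to0$ in $L$ at fixed $(\theta,h)$ or $(x,Y)$, and we use $b\cdot\nabla\theta=|\nabla\psi|^2$ on $\Gamma$. Since $\theta=x^2/2$, this identity reads $\omega=|\nabla y|^2$ on the outgoing axis. $\square$

### 2.2 Matched layer fields

**Definition 2.4: matched fields.** A field $U\in\mathcal A(E)$ is *matched* if it satisfies the two following conditions.

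- **(M1)** At the corner line that ends each separatrix $e$, there is $U^e\in\mathcal A(\overline{\mathbb R})$ such that $U-U^e(h)$ belongs to $r\mathcal A$ on the incoming side and to $\tau\mathcal A$ on the outgoing side.
- **(M2)** For each boundary component of each cell, there is $U^\infty\in\mathcal A(\overline{\mathbb R})$ such that $U-U^\infty(h)\in\sigma^2\mathcal A$ near the corresponding part of $\{\sigma=0\}$.

We say that $U$ *vanishes at the corners* if (M1) holds with all $U^e=0$.

**Lemma 2.5.** If $U$ is matched, there is $u\in\mathcal A(X)$ with layer traces $u_0=U$ and $u_p=0$ for $p\ge1$, such that $Lu\in\sigma^2\mathcal A(X)$.

*Proof:* Each function $\chi(\sigma)U^\infty(h)$ extends to its cell after multiplication by a cut-off in $\Psi$. The extension is constant along the flow, so its image by $L$ is in $\sigma^2\mathcal A$ by Lemma 2.3. Subtracting these functions, we may assume $U\in\sigma^2\mathcal A(E)$.

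In a corner zone we extend $U$ by $U_{\rm in}(r,h)+U_{\rm out}(\tau,h)-U^e(h)$. Elsewhere we extend it independently of the boundary coordinate. A partition of unity gives $u\in\sigma^2\mathcal A(X)$, and $L$ preserves this space. $\square$

### 2.3 The matching relations across the saddles

For a separatrix $e$, let $\pi_\pm e$ be the separatrix that precedes $e$ along the nearby streamlines on the side $\pm\Psi>0$. The maps $\pi_\pm$ are permutations, and their cycles are the boundary components of the cells. For a family $V=(V_e)$ of functions of $h$, we set
$$(\Pi V)_e:=\mathbf 1_{h>0}V_{\pi_+e}+\mathbf 1_{h<0}V_{\pi_-e},\qquad(\mathcal GV)_e:=e^{\Theta_e\partial_h^2}V_e .$$
The profile $\Pi V$ is discontinuous in general. The next lemma shows that its heat flow is nevertheless smooth on $E$.

**Lemma 2.6.** Assume that $V_e'\in\mathcal S$ for all $e$, and set $U[V]:=e^{\theta\partial_h^2}(\Pi V)_e$ along $e$. Then $U[V]$ is smooth on $E$ and $NU[V]=0$. At the corner line that ends $e$, its incoming value is $(\mathcal G\Pi V)_e$ and its outgoing value is $V_e$. On the side $\pm$ of $e$, the function $U[V]-V_{\pi_\pm e}(\pm\infty)$ is flat at $\sigma=0$.

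*Proof:* Only the behaviour at the upstream saddle needs to be checked. Let $e_\pm$ be the separatrices arriving there from $\pm y>0$. For both signs of $x$,
$$\sqrt{2\pi}\;U[V]=\int_0^\infty e^{-(Y-s)^2/2}V_{e_+}(xs)\,\mathrm ds+\int_{-\infty}^0e^{-(Y-s)^2/2}V_{e_-}(xs)\,\mathrm ds .$$
So $U[V]$ is smooth in $(x,Y)$. When $\pm Y>1$, it differs from $(e^{x^2\partial_h^2/2}V_{e_\pm})(h)$ by a function that decays rapidly in $Y$ with all its derivatives. The function $(e^{x^2\partial_h^2/2}V_{e_\pm})(h)$ is smooth in $(x,h)$ up to $h=\pm\infty$, where it is a constant plus a flat function. It equals $V_{e_\pm}(h)$ at $x=0$. $\square$

The matching relations are the system (2.1) below. Variants of it govern the leading order in [3, 14, 19]. We need rapid convergence at infinity on an arbitrary graph, and we prove it in Appendix A.

**Lemma 2.7: solving the matching relations.** Fix a component $\Gamma_v$. Let $g_e\in\mathcal S$, for $e\subset\Gamma_v$, satisfy $\sum_e\int g_e=0$. Then
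$$V=\mathcal G\Pi V+g\tag{2.1}$$
has a solution with $V_e'\in\mathcal S$ for all $e$. It is unique up to one additive constant, and $V_e(\pm\infty)=V_{\pi_\pm e}(\pm\infty)$.

Once the constant is fixed by a linear normalization, $g\mapsto V$ is continuous by the closed graph theorem.

## 3 Construction of the expansion

In each cell, an element of $\mathcal I$ is a function of $\psi$. Its traces from the two sides of a separatrix agree, so it is constant on each $\Gamma_v$. Let $\phi_v$ be a cut-off function of $\Psi$, equal to $1$ near $\Gamma_v$ and supported in a small neighbourhood of it. Then
$$\mathcal I=\mathcal I_{\rm D}\oplus\operatorname{Span}(\phi_v),\qquad\mathcal I_{\rm D}:=\{u\in\mathcal I\mid u_{|\Gamma}=0\}.\tag{3.1}$$
Let $P_{\rm D}$ be the operator defined by $\mathfrak a_0$ on $\mathcal I_{\rm D}$. Its spectrum is discrete.

In this section, $\lambda$ runs over a circle $\Lambda\subset\mathbb C$ that avoids $\operatorname{Sp}P_0\cup\operatorname{Sp}P_{\rm D}$. We treat $\lambda$ as an additional coordinate, so $\mathcal A(M)$ stands for $\mathcal A(M\times\Lambda)$. This costs nothing: each step is an explicit formula, a Borel summation, or a continuous linear map that depends smoothly on $\lambda$.

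### 3.1 Existence for the cell problems

Let $\Omega$ be a cell and $I:=\psi(\overline\Omega)$. If an end of $I$ corresponds to a centre, we require the elements of $\mathcal A(I)$ to be smooth there. For $g$ defined on $\Omega$, let $[g](\psi):=\oint g\,\mathrm dt$ be its integral over one period of the flow.

**Lemma 3.1: transport equation.** Let $j\in\mathbb Z$ and $g\in m^j\mathcal A(\overline\Omega)$. Then $[g]\in m^j\mathcal A(I)$. If $[g]=0$, there is $w\in m^j\mathcal A(\overline\Omega)$ such that $b\cdot\nabla w=g$.

*Proof:* Functions of $\psi$ commute with $b\cdot\nabla$. So we may take $j=0$ and localize in $\psi$. Near a regular streamline the result is clear.

Near a centre, Morse coordinates give $b\cdot\nabla=\omega\partial_\alpha$, where $\alpha$ is the polar angle and $\omega$ is smooth and nonvanishing. Then $[g]$ is smooth and radial, hence a smooth function of $\psi$. If it vanishes, we take $w:=\frac1{2\pi}\int_0^{2\pi}\alpha\,(g/\omega)\circ R_\alpha\,\mathrm d\alpha$, where $R_\alpha$ is the rotation of angle $\alpha$.

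Near a corner of $\overline\Omega$, we have $m=r\tau$ and $b\cdot\nabla=-\omega\mathcal D$. By Proposition 2.2, every element of $\mathcal A$ is, modulo $m\mathcal A$, a finite sum of terms of three kinds:
$$Q(\ln r,\ln\tau),\qquad a(r)\ln^pm,\qquad a(\tau)\ln^pm .$$
Here $Q$ is a polynomial and $a\in t\mathcal A([0,1))$. The operator $\mathcal D$ is onto on each kind. On polynomials it equals $\partial_{\ln r}-\partial_{\ln\tau}$. For the other two kinds we use $\int_0^ta(s)\frac{\mathrm ds}s\in t\mathcal A$.

Since $\mathcal D$ commutes with $m$, iteration and Borel summation solve $b\cdot\nabla w=g$ near each corner, modulo a flat function. We cut off these local solutions and subtract their images from $g$. This leaves $[g]$ unchanged, and $g$ is now flat near the corners.

It remains to integrate $g$ along the flow from a transversal segment. The primitive is in $\mathcal A$ in each flow box along a separatrix. Near a corner it is the sum of an element of $\mathcal A(I)$ and a flat function. Its jump across the segment is $[g]$, which proves both claims. $\square$

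Let $A:=[|\nabla\psi|^2]$ and $B:=[c-\lambda]$. The divergence theorem gives $A'=[\Delta\psi]$. So, for a function $U$ of $\psi$,
$$[(-\Delta+c-\lambda)U]=-(AU')'+BU=:\bar PU .$$
By Lemma 3.1, $A$, $A'$ and $B$ belong to $\mathcal A(I)$. The function $A$ is continuous and positive, except for a simple zero at a centre.

**Lemma 3.2: averaged equation.** For every $g\in m^{-1}\mathcal A(I)$ there is $U\in m\mathcal A(I)$ such that $\bar PU=g$.

*Proof:* Near an end where $m=0$, the operator $-A_{|m=0}\,\partial_m^2$ maps $m^{k+2}\mathbb C[\ln m]$ onto $m^k\mathbb C[\ln m]$ for all $k\ge-1$. The rest of $\bar P$ maps $m^{k+2}\mathcal A$ to $m^{k+1}\mathcal A$. By iteration and Borel summation, we may assume that $g$ is flat at these ends.

As $\lambda\notin\operatorname{Sp}P_{\rm D}$, there is then a variational solution $U$ vanishing where $m=0$. Near such an end,
$$U=U_0+\mathcal VU,\qquad\mathcal VU:=\int_0^m\frac1A\int_0^{m'}BU,$$
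with $U_0\in m\mathcal A$. Therefore $U=\sum_{k<K}\mathcal V^kU_0+\mathcal V^KU$. The sum is in $m\mathcal A$. The last term is $C^K$ and $O(m^K)$, because each application of $\mathcal V$ gains two tangential derivatives and, up to logarithms, two powers of $m$. Hence $U\in m\mathcal A$.

Near a centre, let $t$ be the distance to the end of $I$. Since the energy is finite,
$$\partial_tU=\frac tA\int_0^1(BU-g)(st)\,\mathrm ds .$$
From $U\in L^2$ we get $\partial_tU=O(t^{-1/2})$, so $U$ is continuous. The same formula then shows by induction that $U$ is smooth. $\square$

**Proposition 3.3: cell step.** For every $F\in\sigma^2\rho\mathcal A(X)$ there is $u\in\rho\mathcal A(X)$ such that $Lu-F\in\sigma^3\rho\mathcal A(X)$.

*Proof:* The leading part of $\delta^{-2}F$ at $\sigma=0$ is $\sum_p\ln^p\delta\;F_p$, with $F_p\in m^{-1}\mathcal A(\overline\Omega)$. Lemmas 3.1 and 3.2 give $U_p\in m\mathcal A(I)$ and $w_p\in m^{-1}\mathcal A(\overline\Omega)$ such that
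$$\bar PU_p=[F_p],\qquad b\cdot\nabla w_p=F_p-(-\Delta+c-\lambda)U_p .$$
We set $u:=\chi(\sigma)\sum_p\ln^p\delta\,(U_p+\delta^2w_p)$.

On the support of $\chi(\sigma)$, the ratios $m/\rho$ and $|x|/\tau$ are smooth and positive. Thus $\chi(\sigma)U_p\in\rho\mathcal A$ and $\chi(\sigma)\delta^2w_p\in\sigma^2\rho\mathcal A$. The first function is constant along the flow, so $Lu\in\sigma^2\rho\mathcal A$ by Lemma 2.3. By construction, $Lu$ and $F$ have the same leading part at $\sigma=0$. $\square$

### 3.2 Existence for the layer problems

For each $v$, let $\zeta_v$ be the product of $e^{-h^2}$ and a nonnegative cut-off function on $\Sigma$. We take this cut-off supported near a regular point of $\Gamma_v$, inside $\{\phi_v=1\}$, and normalized so that $\int_\Sigma\zeta_v=\delta+o(\delta)$. We also write $\zeta_v$ for the layer trace.

**Proposition 3.4.** Let $G\in\sigma^2\mathcal A(E)$ vanish at the corners. There are a matched field $U$ and numbers $\kappa_v$ such that $NU=G+\sum_v\kappa_v\zeta_v$.

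*Proof:* We subtract from $G$ the images by $N$ of successive matched fields.

*Step 1: behaviour at the corners.* On either side of a corner line, let $t$ be $r$ or $\tau$. By Lemma 2.3, $N=\mp\omega_0t\partial_t+t\mathcal B$ with $\mathcal B$ tangential. The first term has an inverse $R$ on formal series $\sum_{k\ge1}\sum_{p\le n_k}t^k\ln^pt\;G_{k,p}(h)$, and $R$ preserves $k$. Since $t\mathcal B$ raises $k$, the series
$$\sum_{n\ge0}(-R\,t\mathcal B)^nRG$$
is well defined, and it solves $NU=G$ formally.

Choose a nondecreasing sequence $(n'_j)$ that bounds the power of $\ln\sigma$ at order $\sigma^j$ in the expansion of $G$. The elements of $\sigma^2\mathcal A(\overline{\mathbb R})$ satisfying these bounds form a Fréchet space, stable under tangential operators. It contains all the coefficients of our series. So Borel summation and a cut-off in $t$ give a field in $t\sigma^2\mathcal A$, which is matched. We may now assume that $G$ is flat at the corner lines.

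*Step 2: behaviour towards the cells.* Along a boundary component of a cell, we join the intervals $[0,\Theta_e]$ into a circle. For $|h|\ge1$ on the relevant side, $\tilde G:=G/|\nabla\psi|^2$ is flat at the junctions. It is therefore smooth in $\theta$ on the circle, and it belongs to $\sigma^2\mathcal A$.

Write $\tilde G=G_0(h)+G_1$, where $G_1$ has zero mean in $\theta$. Two integrations give $U^\infty\in\mathcal A$ with $-\partial_h^2U^\infty=G_0$. If $\partial_\theta^{-1}$ denotes the primitive with zero mean, then
$$U^\infty+\sum_{n\ge0}(\partial_\theta^{-1}\partial_h^2)^n\partial_\theta^{-1}G_1$$
solves $(\partial_\theta-\partial_h^2)U=\tilde G$ formally. Its $n$-th term is in $\sigma^{2n+2}\mathcal A$. A Borel sum multiplied by $\chi(\sigma)$ is smooth in $\theta$ on the circle, hence matched.

The new $G$ is flat at $\sigma=0$. It still vanishes at the corners, because of the factor $|\nabla\psi|^2$ in $N$. We apply Step 1 again, now with coefficients in $\mathcal S$. After this, $G$ is flat on all of $\partial E$.

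*Step 3: flat source.* Near a saddle, $G/\omega$ is now smooth in $x$ with values in $\mathcal S$ in the variable $Y$. After a Fourier transform in $Y$, the operator $N/\omega$ becomes $x\partial_x+k\partial_k+1+k^2$. A solution of $NU^0=G$ is thus
$$\widehat{U^0}(x,k):=\int_0^1e^{-(1-s^2)k^2/2}\;\widehat{G/\omega}(sx,sk)\,\mathrm ds .$$
Splitting the integral at $s=\frac12$ shows that $U^0$ is also smooth in $x$ with values in $\mathcal S$.

We continue $U^0$ along each separatrix by solving the heat equation with source $G/|\nabla\psi|^2$. This source is smooth on $(0,\Theta_e]$ with values in $\mathcal S$. Hence $U^0$ is smooth on $E$ and flat at $\sigma=0$. At the corner line that ends $e$, its outgoing value is $0$ and its incoming value is some $g_e\in\mathcal S$.

*Step 4: matching.* For the source $\zeta_v$, Step 3 gives $\sum_{e\subset\Gamma_v}\int g_e>0$. So we can choose the $\kappa_v$ such that all these sums vanish for the source $G+\sum\kappa_v\zeta_v$. Let $U^0$ and $g$ correspond to this source, and let $V$ be given by Lemma 2.7. By Lemma 2.6, $U^0+U[V]$ satisfies (M1) because of (2.1). It satisfies (M2) because $V_e(\pm\infty)$ is constant on the cycles of $\pi_\pm$. $\square$

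**Proposition 3.5: layer step.** For every $F\in\sigma^2\mathcal A(X)$ there are $u\in\mathcal A(X)$ and polynomials $\kappa_v$ in $\ln\delta$ such that
$$Lu-F-\sum_v\kappa_v\zeta_v\in\sigma^2\rho\mathcal A(X).$$

*Proof:* In a corner zone, $F$ equals, modulo $r\mathcal A+\tau\mathcal A$, a polynomial $F_0$ in $(\ln r,\ln\tau)$ with coefficients in $\sigma^2\mathcal A(\overline{\mathbb R})$. Take a polynomial $w$ of the same kind with $-\omega_0\mathcal Dw=F_0$, and cut it off in $(r,\tau)$. We subtract $Lw$ from $F$ at each corner. By Lemma 2.3, the layer traces $F_p\in\sigma^2\mathcal A(E)$ then vanish at the corners.

We apply Proposition 3.4 to each $F_p$, extend the solution by Lemma 2.5, multiply it by $\ln^p\delta$, and sum over $p$. The remainder belongs to $\sigma^2\mathcal A$ and its layer traces vanish. $\square$

### 3.3 Construction of the approximate solution

We write $O(\delta^\infty)$ for an element of $\bigcap_k\delta^k\mathcal A(X)$. All its derivatives in $(z,\delta,\lambda)$ are $O(\delta^k)$ for every $k$.

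**Proposition 3.6.** For every $f\in C^\infty(\Sigma\times\Lambda)$ there is $\tilde u\in\mathcal A(X)$ such that $L\tilde u=\delta^2f+O(\delta^\infty)$.

*Proof: Step 1: iteration.* Let $F\in\sigma^2\rho\mathcal A$. Proposition 3.3 leaves a remainder in $\sigma^3\rho\mathcal A=\delta\sigma^2\mathcal A$. Proposition 3.5, multiplied by $\delta$, reduces this remainder to $\delta\,\sigma^2\rho\mathcal A$. We have gained a factor $\delta$, and we can repeat the two steps.

Starting from $F=\delta^2f$, Borel summation gives $u^f\in\rho\mathcal A(X)$ and $\kappa_v^f\in\mathcal A_0$ such that
$$Lu^f=\delta^2f+\delta\sum_v\kappa^f_v\zeta_v+O(\delta^\infty).\tag{3.2}$$
By the first cell step, $u^f-\chi(\sigma)U^f\in\delta\mathcal A$, where $U^f\in m\mathcal A(I)$ solves $\bar PU^f=[f]$ in each cell. In particular $U^f\in\mathcal I_{\rm D}$, and $u^f\to U^f$ uniformly.

*Step 2: scalar relations.* Apply (3.2) to $f_v:=-(-\Delta+c-\lambda)\phi_v$ and set $w_v:=\phi_v+u^{f_v}$. Then
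$$Lw_v=\delta\sum_{v'}\mathsf K_{v'v}\,\zeta_{v'}+O(\delta^\infty),$$
where the matrix $\mathsf K$ has entries in $\mathcal A_0$. Moreover $w_v\to w_v^0:=\phi_v+U^{f_v}\in\mathcal I$, and $\bar Pw_v^0=0$ in each cell.

We multiply the last display by $\phi_{v'}$ and integrate over $\Sigma$. The transport term disappears, and we get
$$(1+o(1))\,\mathsf K_{v'v}=\int_\Sigma w_v(-\Delta+c-\lambda)\phi_{v'}+o(1)\;\longrightarrow\;\mathfrak a_\lambda(w_v^0,\phi_{v'})=:\mathsf K^0_{v'v}.$$

Suppose that $\mathsf K^0\alpha=0$, and let $w:=\sum\alpha_vw_v^0$. Then $\mathfrak a_\lambda(w,\cdot)$ vanishes on every $\phi_{v'}$. It also vanishes on $\mathcal I_{\rm D}$, since $\bar Pw=0$. By (3.1) and $\lambda\notin\operatorname{Sp}P_0$, we get $w=0$, hence $\alpha_v=w_{|\Gamma_v}=0$.

So $\mathsf K^0$ is invertible, and $\mathsf K^{-1}$ has entries in $\mathcal A_0$ for small $\delta_0$. We conclude with
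$$\tilde u:=u^f-\sum_v(\mathsf K^{-1}\kappa^f)_v\,w_v.\qquad\square$$

## 4 Error estimates

Stability follows from a classical compactness argument, as in [2].

**Lemma 4.1.** Let $\mathsf P$ be the orthogonal projection of $L^2(\Sigma)$ onto the closure of $\mathcal I$. For $\lambda$ in a compact subset of $\mathbb C\setminus\operatorname{Sp}P_0$ and for small $\varepsilon$, the operator $P_\varepsilon-\lambda$ is invertible. Its inverse tends to $(P_0-\lambda)^{-1}\mathsf P$ in the operator norm of $L^2$, uniformly in $\lambda$.

*Proof:* Let $(P_{\varepsilon_n}-\lambda_n)u_n=f_n$, with $\varepsilon_n\to0$, $\lambda_n\to\lambda$, $(u_n)$ bounded in $L^2$, and $f_n\rightharpoonup f$ in $L^2$. Since $b\cdot\nabla$ is skew-symmetric, $(u_n)$ is bounded in $H^1$. A subsequence converges to some $u$, weakly in $H^1$ and strongly in $L^2$.

Multiplying the equation by $\varepsilon_n$ shows that $u\in\mathcal I$. Testing it with elements of $\mathcal I$ shows that $u=(P_0-\lambda)^{-1}\mathsf Pf$.

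This excludes the case $\|u_n\|=1$, $f_n\to0$. As $P_\varepsilon-\lambda$ has index $0$, it is invertible with a uniform bound. The same argument, applied to an arbitrary bounded sequence $(f_n)$, gives the convergence in norm. $\square$

*Proof of Theorem 1.1:* First let $\lambda$ run over a circle $\Lambda$ as in Section 3. The error $u_\varepsilon-\tilde u$ satisfies
$$(P_\varepsilon-\lambda)(u_\varepsilon-\tilde u)=O(\delta^\infty).$$
By Lemma 4.1, it is $O(\delta^k)$ in $L^2$ for all $k$. The same holds in every Sobolev space by elliptic regularity, since each derivative costs a fixed power of $\delta$. Differentiating the equation gives the same bounds for the derivatives in $\delta$ and $\lambda$. So the error is flat, and $u_\varepsilon\in\mathcal A(X\times\Lambda)$.

For a fixed $\lambda\notin\operatorname{Sp}P_0$, we take the mean of the resolvent over a small admissible circle centred at $\lambda$. This gives $u_\varepsilon\in\mathcal A(X)$. If $c=0$, then $0$ is a simple eigenvalue of $P_0$ and of $P_\varepsilon$, with the mean value as spectral projection. When $\int f=0$, the function $(P_\varepsilon-\lambda)^{-1}f$ is thus holomorphic in a fixed disc around $0$, and the same argument applies.

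Points 1 and 2 follow from Proposition 2.2(2). For point 3, note that $\delta$ is locally the product of the boundary coordinates, up to a smooth positive factor. The area element at fixed $\delta$ is a smooth multiple of the measure in Proposition 2.2(4). For instance, in a corner zone, $|\mathrm dx\,\mathrm dy|=\rho\,\frac{\mathrm dr}r\frac{\mathrm dh}{\langle h\rangle}$. Therefore $\int gu_\varepsilon\in\mathcal A_0$. $\square$

*Proof of Theorem 1.2:* Take a small admissible circle $\Lambda$ around $\lambda_0$. By Lemma 4.1, the corresponding spectral projection of $P_\varepsilon$ converges in norm, so it has rank one. Choose a real $f\in C^\infty(\Sigma)$ that is not orthogonal to the eigenfunction of $P_0$. The eigenvalue of $P_\varepsilon$ inside $\Lambda$ is
$$\frac{\oint_\Lambda\lambda\int_\Sigma f\,(P_\varepsilon-\lambda)^{-1}f\;\mathrm d\lambda}{\oint_\Lambda\int_\Sigma f\,(P_\varepsilon-\lambda)^{-1}f\;\mathrm d\lambda}.$$
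The numerator and the denominator are in $\mathcal A_0$, and the denominator has a nonzero limit. This proves point 1.

For point 2, take $c=0$. Then $P_\varepsilon(\varepsilon\eta_\varepsilon)=-b\cdot\xi$, which has zero mean, and
$$\varepsilon D_\varepsilon=\varepsilon^2-\frac1{|\Sigma|}\int_\Sigma(b\cdot\xi)\,\varepsilon\eta_\varepsilon .$$
Theorem 1.1 concludes the proof. $\square$

## 5 The cellular flow

We now prove Theorem 1.3. Here $b=(\sin x_1\cos x_2,\,-\cos x_1\sin x_2)$, and $\Theta_e=2$ for all $e$. The flow turns counterclockwise in the cell $\Omega:=(0,\pi)^2$. It is invariant under the quarter turn about the centre of $\Omega$, so $D_\varepsilon$ does not depend on $\xi$. We take $\xi=(1,0)$ and $\lambda=c=0$, and we set
$$T:=x_1-\tfrac\pi2+\eta_\varepsilon,\qquad\text{so that}\quad LT=0 .$$

By uniqueness, $\eta_\varepsilon$ is odd in $x_1$ and even in $x_2$, and $T$ is odd under the half turn about the centre of $\Omega$. In particular $T=-\frac\pi2$ on $x_1=0$ and $T=\frac\pi2$ on $x_1=\pi$. By the maximum principle, $\eta_\varepsilon$ is uniformly bounded. Since it belongs to $\delta^{-2}\mathcal A(X)$, it belongs to $\mathcal A(X)$.

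All the terms of the expansion of $T$ inside $\Omega$ vanish. Indeed, a nonzero term of lowest order would be a smooth function $U$ of $\psi$. The equation two orders later gives $(AU')'=0$. So $U$ is constant, and it is zero by symmetry. Thus $T$ is flat at $\overline\Omega$. By reflection, it is a fixed constant plus a flat function at every cell face.

### 5.1 Structure of the expansion

Along a separatrix, we use as coordinates $h$ and the variable $x_1$ or $x_2$ that runs along it. We write $T\sim\sum\delta^k\ln^p\delta\;T_{k,p}$. In these coordinates, $L$ is a series in $\delta^2$ with first term $N$. For $(k,p)\ne(0,0)$, the field $T_{k,p}$ is periodic and flat at $\sigma=0$.

The four corners of $\Omega$ are equivalent. At the origin we use the coordinates $r:=\sin x_2$, $t:=\delta/r$ and $h\in\mathbb R$, so that $\sin x_1=th$. With $\vartheta:=h\partial_h$ and $\mathcal D=r\partial_r-t\partial_t$, the chain rule gives
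$$-L=\sqrt{(1-r^2)(1-t^2h^2)}\;\mathcal D+r^2\partial_h^2+t^2(\vartheta+\mathcal D)(\vartheta+\mathcal D-1)-r^2t^2\big(\vartheta^2+(\vartheta+\mathcal D)^2\big).\tag{5.1}$$
By Proposition 2.2,
$$T\sim\sum_{i,j\ge0}r^it^jS_{i,j},$$
where $S_{i,j}$ is a polynomial in $(\ln r,\ln t)$ with coefficients depending on $h$. Since $rt=\delta$, the expansion of $T_{k,p}$ at the corner is the coefficient of $\ln^p\delta$ in
$$\sum_ir^{i-k}S_{i,k}\ \text{ at fixed $r$ (incoming side)},\qquad\sum_jt^{j-k}S_{k,j}\ \text{ at fixed $t$ (outgoing side)}.\tag{5.2}$$

**Lemma 5.1.** We have $T_{k,p}=0$ unless $k$ is even and $p\le k/2$. The fields $T_{0,0}$ and $T_{2,1}$ are bounded solutions of the heat equation on each separatrix. At each corner line:

- $T_{0,0}$ has the same incoming and outgoing value $U$;
- the outgoing value of $T_{2,1}$ is its incoming value plus $\mathcal KU:=(h^2U')'$.

*Proof:* We prove the first claim by induction on $k$, together with the following one: if $\min(i,j)=k$, then $S_{i,j}$ has degree at most $k/2$, and it vanishes unless $i$ and $j$ are even.

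By (5.1), $(i-j+\mathcal D)S_{i,j}$ is a combination of derivatives of the $S_{i-2i',j-2j'}$ with $(i',j')\in\mathbb N^2\setminus\{0\}$. Taking $i=j=k$ and using the induction hypothesis, we get
$$S_{k,k}=S^*+\sum_p\ln^p\delta\;V_p(h),$$
where $S^*$ has degree at most $k/2$ and vanishes if $k$ is odd.

Assume that $k$ is odd or that $p>k/2$. Then $NT_{k,p}=0$, because the $T_{k-2l,p}$ with $l\ge1$ vanish. By (5.2), $T_{k,p}$ is bounded, and its incoming and outgoing values are both $V_p$. Bounded solutions of the heat equation are unique, so these values solve (2.1) with $g=0$. They tend to $0$ at infinity, so they vanish by Lemma 2.7.

This proves the claims for $T_{k,p}$ and $S_{k,k}$. The claims for $S_{i,j}$ with $i\ne j$ follow, since $i-j+\mathcal D$ is invertible on polynomials and preserves the degree.

Finally, let $U:=S_{0,0}$. At orders $r^2$ and $t^2$, (5.1) gives $S_{2,0}=-U''/2$ and $S_{0,2}=h^2U''/2$. At order $r^2t^2$, it gives
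$$\mathcal DS_{2,2}=h^2S_{2,0}-S_{0,2}-S_{0,2}''-(h^2S_{2,0})''+2\vartheta^2U=\mathcal KU .$$
Hence $S_{2,2}=\mathcal KU\ln r+V_1\ln\delta+V_0$. Since $\ln r=\ln\delta-\ln t$, (5.2) shows that $T_{2,1}$ is bounded, with incoming value $V_1$ and outgoing value $V_1+\mathcal KU$. Moreover $NT_{2,1}=0$, because $T_{0,1}=0$. $\square$

The flux $J:=\int_0^\pi(\varepsilon\partial_1T-b_1T)\,\mathrm dx_2$ does not depend on $x_1$. Integrating $T\,LT$ over $\Omega$ gives $\varepsilon\int_\Omega|\nabla T|^2=\pi J$, so $D_\varepsilon=J/\pi$. We compute $J$ at $x_1=\frac\pi2$. By symmetry, we may integrate over $|x_2|<\frac\pi2$, where $\sin x_2=\delta h$. As asymptotic series,
$$\pi D_\varepsilon\sim-\delta\int_{\mathbb R}T\,\mathrm dh+\delta^3\int_{\mathbb R}\frac{\partial_1T}{\sqrt{1-\delta^2h^2}}\,\mathrm dh .$$
Together with Lemma 5.1, this proves the first claim of Theorem 1.3, and
$$D_\varepsilon=\nu_0\delta-2\nu_1\delta^3\ln\delta+O(\delta^3),\qquad\nu_0=-\frac1\pi\int T_{0,0}\,\mathrm dh,\quad\nu_1=\frac1{2\pi}\int T_{2,1}\,\mathrm dh .\tag{5.3}$$
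The heat equation preserves both integrals, so we can evaluate them at the downstream end of the bottom side of $\Omega$.

### 5.2 Computation of the coefficients

Let $p(h)$ be the value of $T_{0,0}$ at the downstream end of the bottom side. Let $q(h)$ be the value of $T_{0,0}-\frac\pi2$ at the downstream end of the right side. Let $\dot p,\dot q$ be the values of $T_{2,1}$ at the same places. The functions $p,\dot p$ are even and $q,\dot q$ are odd.

We set $w:=p-\frac\pi2+\mathrm iq$ and $\dot w:=\dot p+\mathrm i\dot q$. Lemma 5.1 and the half turn symmetry give
$$w=\mathrm i\,e^{2\partial_h^2}\big(\operatorname{sgn}(h)\,w\big)-\pi,\qquad\dot w=\mathrm i\,e^{2\partial_h^2}\big(\operatorname{sgn}(h)(\dot w+\mathcal Kw)\big),\tag{5.4}$$
with $w(+\infty)=-\frac\pi2(1+\mathrm i)$ and $\dot w(+\infty)=0$.

*Step 1: leading order.* This is Soward's Wiener–Hopf problem [18]. Let
$$F_\pm(k):=w(0)+\int_0^{\pm\infty}e^{\mathrm ikh}w'(h)\,\mathrm dh,\qquad\gamma:=e^{-2k^2},\qquad\varphi:=\arctan\gamma .$$
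The functions $F_\pm$ are bounded and holomorphic in $\pm\operatorname{Im}k>0$, and smooth up to the real axis. We differentiate (5.4) and take its Fourier transform:
$$F_+-F_-=\mathrm i\gamma(F_++F_-),\qquad\text{that is,}\qquad F_+=e^{2\mathrm i\varphi}F_- .$$
By Liouville's theorem,
$$F_\pm(k)=w(0)\exp\Big(\frac1\pi\int\frac{\varphi(s)}{s-k}\,\mathrm ds\Big),$$
and $w(0)\ne0$ because $F_+(0)=w(+\infty)$. On the real axis,
$$\frac{F_\pm'}{F_\pm}=a\pm\mathrm i\varphi',\qquad a(k):=\frac1\pi\,\mathrm{p.v.}\!\int\frac{\varphi'(s)}{s-k}\,\mathrm ds,$$
where $a$ is real and even. We also have
$$\varphi'=-2k\sin2\varphi,\qquad\sin2\varphi=\operatorname{sech}(2k^2).\tag{5.5}$$

Now $\int_0^\infty(w-w(+\infty))=\mathrm iF_+'(0)=\mathrm i\,a(0)F_+(0)$. The real part gives $\int_{\mathbb R}p=\pi a(0)$. Using $\int_0^\infty u^{s-1}\operatorname{sech}u\,\mathrm du=2\Gamma(s)\beta(s)$, we obtain
$$\nu_0=-a(0)=\frac2\pi\int_{\mathbb R}\operatorname{sech}(2k^2)\,\mathrm dk=\sqrt{\tfrac8\pi}\,\beta(\tfrac12).$$

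*Step 2: the logarithmic term.* Define $\dot F_\pm$ from $\dot w$ in the same way, and write $\dot F_\pm=F_\pm\Phi_\pm$. The $\Phi_\pm$ are bounded and holomorphic, and $\Phi_+(0)=0$. Two integrations by parts show that the transforms associated with $\mathcal Kw$ are $k^2F_\pm''$.

Let $M:=F_++F_-$. Then $(1\mp\mathrm i\gamma)F_\pm=\frac12(1+\gamma^2)M$, and the second equation of (5.4) becomes
$$\Phi_+-\Phi_-=\mathrm ik^2\sin(2\varphi)\,\frac{M''}M .$$
Thus $\Phi_\pm$ is the Cauchy integral of the right-hand side plus a constant, and
$$\Phi_+'(0)=\frac1{2\pi}\int_{\mathbb R}\sin(2\varphi)\frac{M''}M\,\mathrm dk .$$
Since $M=2\cos\varphi\;e^{-\mathrm i\varphi}F_+$, we have
$$\frac{M''}M=a^2+\frac{(\cos\varphi)''}{\cos\varphi}+\big(a'-2a\varphi'\tan\varphi\big),$$
and the last bracket is odd. In particular $\Phi_+'(0)$ is real. As in Step 1, $\int_{\mathbb R}\dot p=\pi\Phi_+'(0)$, so $\nu_1=\frac12\Phi_+'(0)$ by (5.3).

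*Step 3: evaluation.* Let $Z:=\int_{\mathbb R}\varphi'^2\sin2\varphi$. An integration by parts gives
$$\int\sin(2\varphi)\frac{(\cos\varphi)''}{\cos\varphi}=2\int\sin\varphi\,(\cos\varphi)''=Z .$$
The function $(a+\mathrm i\varphi')^3$ extends holomorphically to the upper half-plane and decays at infinity. Cauchy's formula at $k=0$ and (5.5) give
$$-\pi\nu_0^3=\int\frac{3a^2\varphi'-\varphi'^3}k\,\mathrm dk=-6\int a^2\sin2\varphi+2Z .$$
Therefore
$$\nu_1=\frac1{4\pi}\Big(\frac{\pi\nu_0^3}6+\frac{4Z}3\Big)=\frac{\nu_0^3}{24}+\frac Z{3\pi}.$$
Finally, $2\operatorname{sech}^3=\operatorname{sech}-\operatorname{sech}''$, and the Mellin transform of $\operatorname{sech}''$ is $2\Gamma(s)\beta(s-2)$. Hence
$$Z=\sqrt2\int_0^\infty u^{1/2}\operatorname{sech}^3u\,\mathrm du=\sqrt{\tfrac\pi2}\,\big(\beta(\tfrac32)-\beta(-\tfrac12)\big).$$
The functional equation $\beta(1-s)=(2/\pi)^s\sin(\pi s/2)\Gamma(s)\beta(s)$ gives $\beta(-\frac12)=\beta(\frac32)/\pi$. This yields the announced value of $\nu_1$ and completes the proof of Theorem 1.3. $\square$

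## A Appendix: proof of Lemma 2.7

Norms and scalar products are those of $\bigoplus_{e\subset\Gamma_v}L^2(\mathbb R)$. On this space, $\Pi$ is unitary and $\mathcal G$ is a contraction.

*Step 1: existence.* For $\mu\in(0,1)$, let $V\in L^2$ solve $V=\mu\,\mathcal G\Pi V+g$, and let $W:=\mathcal G\Pi V$. From $\|V-g\|^2=\mu^2\|W\|^2$ we get
$$\big(\|\Pi V\|^2-\|W\|^2\big)+(1-\mu^2)\|W\|^2\le2|\langle g,V\rangle| .$$
By Plancherel's theorem, the first bracket controls $\|W'\|^2+\|\Pi V-W\|^2$. With $Q:=\|V'\|+\|V-\Pi V\|$, it follows that
$$Q^2+(1-\mu)\|W\|^2\le C\big(1+|\langle g,V\rangle|\big),\tag{A.1}$$
where $C$ does not depend on $\mu$.

The function $V_e-V_{\pi_\pm e}$ has norm at most $CQ$ in $H^1(\mathbb R_\pm)$, so its value at $0$ is at most $CQ$ in modulus. Now $\pi_+e$ and $\pi_-e$ are the two separatrices arriving at the upstream saddle of $e$, and $\Gamma_v$ is connected. Hence there is a number $c_\mu$ such that
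$$|V_e(h)-c_\mu|\le CQ\langle h\rangle^{1/2}\qquad\text{for all }e\text{ and }h .$$
As $\sum_e\int g_e=0$, this gives $|\langle g,V\rangle|\le CQ$. By (A.1), $Q$ is bounded and $(1-\mu)\|W\|\to0$ as $\mu\to1$.

We can therefore pass to the limit, along a subsequence, in
$$V-c_\mu=\mathcal G\Pi(V-c_\mu)+g-(1-\mu)W .$$
We obtain a solution of (2.1), still denoted $V$, with $V'\in L^2$ and $V=O(\langle h\rangle^{1/2})$. By (2.1), it is smooth.

*Step 2: behaviour at infinity.* Let $\chi_+$ be smooth, equal to $0$ for $h\le0$ and to $1$ for $h\ge1$. Let $\Pi_+$ be the permutation matrix of $\pi_+$, and set $\tilde V:=\chi_+V$. By (2.1) and the Gaussian decay of the heat kernel,
$$(\mathrm{id}-\mathcal G\Pi_+)\tilde V\in\mathcal S .$$
The symbol $\mathsf M(k)$ of $\mathrm{id}-\mathcal G\Pi_+$ has one block for each cycle of $\pi_+$. The determinant of a block is $1-e^{-\Theta k^2}$, where $\Theta$ is the sum of the $\Theta_e$ over the cycle. Hence $k^2\mathsf M(k)^{-1}$ is smooth, with polynomially bounded derivatives.

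It follows that $\tilde V''\in\mathcal S$. Since $\tilde V'\in L^2$, we get $\tilde V'\in\mathcal S$. The side $h<0$ is treated in the same way. Letting $h\to\pm\infty$ in (2.1) gives $V_e(\pm\infty)=V_{\pi_\pm e}(\pm\infty)$.

*Step 3: uniqueness.* Let $g=0$ and $U_e:=e^{\theta\partial_h^2}(\Pi V)_e$. The energy identity for the heat equation gives
$$2\sum_e\int_0^{\Theta_e}\!\!\int_{\mathbb R}|\partial_hU_e|^2=\int_{\mathbb R}\sum_e\big(|(\Pi V)_e|^2-|V_e|^2\big)=0,$$
because $\pi_+$ and $\pi_-$ are permutations. So each $U_e$ is constant, and $V_e=V_{\pi_+e}=V_{\pi_-e}$. Since $\Gamma_v$ is connected, all these constants coincide. $\square$
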